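# The exponent of three-voter Kemeny aggregation is 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kemeny rank aggregation was recently shown to be NP-hard for three voters. We determine how hard it is. For three rankings of $m$ candidates, we compute a Kemeny ranking in time $2^{\tilde O(m^{2/3})}$, and we show that time $2^{o(m^{2/3})}$ is impossible under the Exponential Time Hypothesis (ETH). For five voters we exclude time $2^{o(m)}$. This also gives tight ETH lower bounds for unweighted Feedback Arc Set in Tournaments.

## 1. Introduction

Given $n$ rankings (*votes*) of $m$ candidates, a *Kemeny ranking* minimizes the total number of pairwise disagreements with the votes. KEMENY SCORE asks whether this minimum is at most a given number.

**Previous results.** The problem is easy for $n\le2$. It is NP-hard for even $n\ge4$ [6, 2] and for odd $n\ge7$ [1]. Peters [12] and, independently, Madarasi [10] proved NP-hardness for $n=3$. Madarasi also proved that three-voter winner determination is $\Theta_2^p$-complete.

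These results leave the running time open. Peters's reduction turns an $N$-vertex graph into $\Theta(N^5)$ candidates, so under ETH it excludes time $2^{o(m^{1/5})}$. Dynamic programming takes time $2^m m^{O(1)}$, and I know of no earlier $2^{o(m)}$ algorithm for three voters. For even $n\ge4$, the reduction of [6, 2] has linear size and excludes such an algorithm under ETH.

For odd $n$ there are no majority ties, and tight bounds were missing even for unweighted Feedback Arc Set in Tournaments (FAST). FAST with solution size $K$ is solvable in time $2^{O(\sqrt K)}m^{O(1)}$ [7, 9]. The best lower bound I know, due to Bliznets et al. [3], excludes times $2^{O(\sqrt m/\log^c m)}$ and $2^{O(K^{1/4}/\log^cK)}m^{O(1)}$ for some $c$, under randomized ETH. They leave the gap open. (The tight bound in [9] is for a weighted version that permits ties.)

**New results.** The notation $\tilde O$ hides factors polylogarithmic in $m$.

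**Theorem A.** *A Kemeny ranking of three votes can be computed deterministically in time $2^{\tilde O(m^{2/3})}$ and polynomial space.*

**Theorem B.** *Under ETH, KEMENY SCORE with three votes has no $2^{o(m^{2/3})}$-time algorithm, even if every pair of candidates is split 2-to-1.*

**Theorem C.** *Under ETH, for every fixed odd $n\ge5$, KEMENY SCORE with $n$ votes has no $2^{o(m)}$-time algorithm, even if all majority margins are $\pm1$. Consequently, FAST has no algorithm with running time $2^{o(m)}$ or $2^{o(\sqrt K)}m^{O(1)}$.*

Theorem B is proved by a polynomial-time reduction, so it strengthens the main theorem of [12]. By Theorem A it is optimal up to logarithmic factors in the exponent. Under ETH, three is thus the only fixed number of voters for which the problem is both NP-hard and solvable in subexponential time.

**Notation.** Let $X$ be the candidate set and $p_v(x)$ the position of $x$ in vote $v$. Put
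$$\mu_v(x,y)=\operatorname{sign}\big(p_v(y)-p_v(x)\big),\qquad \mu=\sum_v\mu_v .$$
Ranking $x$ after $y$ costs $\mu(x,y)$ more than ranking $x$ before $y$. We write $x\to y$, and say that $x$ *beats* $y$, if $\mu(x,y)>0$. Brackets around a statement denote its indicator.

## 2. The algorithm

Fix three votes and an optimal ranking $\sigma:X\to[m]$. Assume that $m$ is large, and put $k=\lceil m^{2/3}\rceil$.

We show that $\tilde O(k)$ bits of *advice* about $\sigma$ suffice to split the problem into two independent, balanced parts. The algorithm tries all advice strings and recurses.

### 2.1 A short approximate description of $\sigma$

For a candidate $x$ and a position $s\in[m]$, define
$$\Phi_x(s)=\sum_{y:\,\sigma(y)\le s}\mu(x,y),\qquad \rho_x(s)=\Phi_x(s)-\Phi_x(\sigma(x)).$$
The *regret* $\rho_x(s)$ is the change in cost when $x$ alone is moved to just after position $s$. It is nonnegative, so $\rho_x=\Phi_x-\min\Phi_x$.

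**Lemma 1.** *For some integer $\eta=\Theta(m^{1/3}\log m)$, advice of length $\tilde O(k)$ lets us compute in polynomial time integers $\tilde\rho_x(s)$ with $|\tilde\rho_x(s)-\rho_x(s)|\le\eta$ for all $x,s$.*

*Proof.* Let $g=\lceil m^{1/3}\rceil$. For every dyadic interval $I$ of positions and every vote $v$, list every $g$-th member of $\sigma^{-1}(I)$ in the order of $v$. There are $O((m/g)\log m)$ entries. They determine $\sum_{y\in\sigma^{-1}(I)}\mu_v(x,y)$ within $O(g)$ for every $x$. Each prefix of $[m]$ is a disjoint union of $O(\log m)$ dyadic intervals. ∎

Note that $m/\eta$, $\sqrt{\eta m}$ and $\eta m/k$ are all $\tilde O(k)$.

Cut each vote $v$ into consecutive groups of $\eta$ candidates, the last possibly smaller. These are the *$v$-slabs*. A *box* is the set of all candidates whose three positions $p_v$ lie in three prescribed intervals. For an interval $I'$ and an integer $D$, put
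$$N(I',D)=\{x:\tilde\rho_x(s)\le D\text{ for some }s\in I'\}.$$

A *model* $q$ gives each candidate $x$ a probability distribution $q_x$ with support $\{s:\tilde\rho_x(s)\le\eta\}$. This support contains $\sigma(x)$, and all its positions have regret at most $2\eta$. For $T\subseteq X\times[m]$ write
$$\sigma(T)=|\{x:(x,\sigma(x))\in T\}|,\qquad q(T)=\sum_{(x,s)\in T}q_x(s).$$

The model predicts that $x$ lies in a set $E$ of positions when $q_x(E)\ge\frac12$. Its possible errors on a set $S$ of candidates are
$$\operatorname{Err}(S,E)=\big\{(x,s):x\in S,\ [s\in E]\ne[q_x(E)\ge\tfrac12]\big\}.$$
With $u_x(E)=q_x(E)(1-q_x(E))$, we have
$$q(\operatorname{Err}(S,E))\le2\sum_{x\in S}u_x(E).\tag{1}$$

The following sets are called *tests*. Intervals may be empty.

1. $(Y\cap N(I',D))\times I$, for a box $Y$, intervals $I,I'$ and an integer $D$.
2. $\operatorname{Err}(X,E)$, where $E$ is a union of two intervals.
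3. For a vote $v$ and intervals $I,I'$, the union over all $v$-slabs $S$ of $\operatorname{Err}(S,I_S)$. Here $I_S\in\{I,I'\}$ minimizes $q(\operatorname{Err}(S,I_S))$, with ties going to $I$.

Given $\tilde\rho$ and $q$, each test is computable in polynomial time from an $O(\log m)$-bit name. The next proof is a boosting argument in the style of [13].

**Lemma 2.** *Further advice of length $\tilde O(k)$ lets us compute in polynomial time a model $q$ such that all its tests satisfy*
$$\sigma(T)\le2q(T)+\eta,\qquad q(T)\le2\sigma(T)+2\eta.\tag{2}$$

*Proof.* Start with uniform distributions on the supports. The potential $\sum_x\log_2q_x(\sigma(x))$ is initially at least $-m\log_2m$ and is never positive.

If a test $T$ violates the first inequality, double all probabilities in $T$ and renormalize. Since $\log_2(1+t)\le2t$, the potential rises by at least $\sigma(T)-2q(T)>\eta$. If $T$ violates the second, halve them instead. Since $-\log_2(1-t/2)\ge t/2$, the potential rises by at least $q(T)/2-\sigma(T)>\eta$.

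The process stops within $(m\log_2m)/\eta$ steps. The advice names the test and the direction of each step. Unnormalized weights are powers of two with polynomially bounded exponents. ∎

Fix this model. Every set $X\times I$ is a test, so
$$\sum_xq_x(I)\le2|I|+2\eta.\tag{3}$$
In particular, a single position has total probability at most $4\eta$.

### 2.2 Configurations that optimality forbids

We use two kinds of *objects*. Each has a candidate set and two disjoint intervals $I,I'$ of positions.

- A *$D$-stream from $I$ to $I'$* is a subset of $\sigma^{-1}(I)$ in which every member has a position of regret at most $D$ in $I'$. Its *mass* is its size.
- A *bundle* $(Y;I,I')$ consists of a box $Y$ and intervals $I<I'$. Its *mass* is $\sum_{x\in Y}q_x(I)q_x(I')$.

By (2) for tests of the first kind, a bundle of mass $M$ contains a $2\eta$-stream of size at least $M/2-\eta$ from $I$ to $I'$. It contains another from $I'$ to $I$. So a bundle can be used in either direction.

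Two objects are *separated* if their four intervals are pairwise disjoint and every vote ranks one candidate set entirely before the other. Then $\mu$ has a constant value $\mu_{12}$ between the two sets, and we define
$$J_{12}=\mu_{12}\big([I_1'>I_2']-[I_1'>I_2]-[I_1>I_2']+[I_1>I_2]\big).$$
This is symmetric in the two objects, and it changes sign when the direction of one is reversed. Since margins are odd, it is nonzero exactly when the objects *cross*, meaning that their intervals alternate. If $I_1<I_2<I_1'<I_2'$, then $J_{12}=-\mu_{12}$.

**Lemma 3.** *Let $D\ge2\eta$ be an integer. Take three pairwise separated objects of mass at least $20D$. Suppose all are bundles, except that one may be a $D$-stream. If one of them crosses the other two, then $J_{12}J_{13}J_{23}=1$. In particular, all three pairs cross.*

*Proof.* Choose $\ell\in\{2,3\}$ of the objects and a direction for each chosen bundle. From each resulting stream take $t=7D$ candidates. Move them all simultaneously to positions of regret at most $D$ in their target intervals. A move to $s$ uses the real coordinate $s+\varepsilon$, with a different $\varepsilon\in(0,1)$ for each candidate.

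The change in cost is the sum of the individual regrets plus a correction for each pair of moved candidates. If $x$ moves from $a$ to $b$ and $y$ from $a'$ to $b'$, the correction is
$$\mu(x,y)\big([b>b']-[b>a']-[a>b']+[a>a']\big).$$
For different streams, this is the corresponding $J_{ij}$.

Within one stream, with $a<a'$, the correction is $0$ or $-\mu(x,y)$. We cannot have $\mu(x,y)=-3$, because exchanging $x$ and $y$ would then bring $\sigma$ strictly closer to every vote. As there are only three votes, the correction is at most $1$.

Optimality gives
$$0\le\ell tD+\ell t^2/2+t^2\sum_{i<j}J_{ij}.$$
Hence the integer $\sum_{i<j}J_{ij}$ is at least $-1$, for every choice of directions.

Taking $\ell=2$ shows that $|J_{ij}|\le1$. Now let object 1 cross the others, and choose directions so that $J_{12}=J_{13}=-1$. We never need to reverse the stream, since reversing all three objects changes no $J_{ij}$. Taking $\ell=3$ gives $J_{23}=1$. The product does not depend on the directions. ∎

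**Separating objects.** Two bundles whose masses exceed a large constant times $\eta$ can be shrunk to separated bundles, each keeping a constant fraction of its mass.

To see this, view a bundle as the measure $q_x(a)q_x(b)$ on triples $(x,a,b)\in Y\times I\times I'$. Seven comparisons must become constant: three between vote positions and four between output positions. For each comparison, take the medians of the two coordinates involved. The bundle with the smaller median keeps the part strictly below its median, and the other keeps the part strictly above its own. By (3), a mass $M$ drops to no less than $M/2-4\eta\ge M/4$.

The same argument separates a bundle from a stream if their four intervals are already disjoint, since only the votes need treatment. Further shrinking preserves separation. So we can separate any constant number of such pairs at once.

Call a mass *heavy* if it is at least $C_0\eta$, for a sufficiently large absolute constant $C_0$.

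**Lemma 4.**

(a) *No three heavy bundles with six pairwise disjoint intervals have exactly two crossing pairs.*

(b) *Let $H_1<H_2<H_3<H_4$ be intervals, and define measures on $X$ by*
$$\alpha(x)=q_x(H_1)q_x(H_3),\qquad\beta(x)=q_x(H_2)q_x(H_4).$$
*Let $Y_1,\dots,Y_4$ be boxes with $\alpha(Y_1),\beta(Y_2),\alpha(Y_3),\beta(Y_4)$ heavy. If $\mu$ has a constant value $\mu_{ij}$ on $Y_i\times Y_j$ for all odd $i$ and even $j$, then $\mu_{12}\mu_{14}\mu_{32}\mu_{34}=1$.*

*Proof.* For (a), separate the bundles and apply Lemma 3. For (b), separate the bundles $(Y_i;H_1,H_3)$ for odd $i$ and $(Y_j;H_2,H_4)$ for even $j$. Lemma 3 gives $\mu_{12}\mu_{32}J_{13}=1=\mu_{14}\mu_{34}J_{13}$. Multiply these identities and use $J_{13}^2=1$. ∎

### 2.3 Crossing bundles barely interleave in any vote

**Lemma 5.** *For $\alpha,\beta$ as in Lemma 4(b) and every vote $v$,*
$$\sum_{v\text{-slabs }S}\min\{\alpha(S),\beta(S)\}=O(\sqrt{\eta m}).$$

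*Proof.* By symmetry take $v=1$. Put weights on ordered pairs $(x,y)$ within each slab $S$, with total $\min\{\alpha(S),\beta(S)\}$, so that the $x$-marginal is at most $\alpha$ and the $y$-marginal is at most $\beta$. Each slab carries weight at most $\eta$. We consider only pairs of positive weight.

A *threshold* is a gap in a vote. A pair *straddles* it if its members lie on opposite sides.

**Step 1. The pairs straddling both a given threshold in vote 2 and a given threshold in vote 3 have weight $O(\eta)$.**

Suppose their weight exceeds $16(C_0+1)\eta$. Keep a quarter of this weight on which the sides of $x$ are fixed. Split the 1-slabs into four consecutive groups, each carrying at least $C_0\eta$ of it. Let $Y_i$ be the part of group $i$ that lies on the sides of $x$ if $i$ is odd, and on the sides of $y$ if $i$ is even.

These are boxes, and $\mu_{ij}=c+\operatorname{sign}(j-i)$ for a fixed $c\in\{-2,0,2\}$. The product in Lemma 4(b) is $(c+1)^3(c-1)\ne1$, a contradiction.

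**Step 2. The pairs straddling any one threshold have weight $O(\sqrt{\eta m})$.**

In vote 1 the weight is at most $\eta$. By symmetry it remains to treat a threshold in vote 3, straddled by weight $\kappa>0$. Sum Step 1 over all thresholds of vote 2 and apply Markov's inequality. Pairs of weight at least $\kappa/2$ then satisfy $|p_2(x)-p_2(y)|\le d$, for an integer $d=O(\eta m/\kappa)$.

Consider such a pair. There are positions $s_i\in H_i$ such that $x$ has regret at most $2\eta$ at $s_1,s_3$, and $y$ has regret at most $2\eta$ at $s_2$. Let $G=\rho_x-\rho_y$. For $s<s'$,
$$G(s')-G(s)=\sum_{z:\,s<\sigma(z)\le s'}\big(\mu(x,z)-\mu(y,z)\big).$$
Votes 1 and 2 contribute at most $2(\eta+d)$ in absolute value. The contribution of vote 3 is nonnegative if it ranks $x$ before $y$, and nonpositive otherwise.

In the first case compare $s_2$ with $s_3$, and in the second compare it with $s_1$. Since $G(s_1),G(s_3)\le2\eta$, both cases give $G(s_2)\le2d+4\eta$. Thus $\rho_x(s_2)\le2d+6\eta$.

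It follows that $Y=N(H_2,2d+7\eta)$ has $\alpha(Y)\ge\kappa/2$. Put $D=2d+8\eta$, and suppose that $\kappa$ exceeds a large constant times $D$. By (3), we can split $H_3$ into intervals $H^-<H^0<H^+$, each satisfying
$$\sum_{x\in Y}q_x(H_1)q_x(H^\bullet)\ge\kappa/10.$$
We obtain three bundles and, by (2), a $D$-stream, all of mass $\Omega(\kappa)$:
$$A^\pm=(X;H_1,H^\pm),\qquad B=(X;H_2,H_4),\qquad Z=Y\cap\sigma^{-1}(H^0)\text{ from }H^0\text{ to }H_2.$$

Separate every pair of these objects except $\{B,Z\}$. As $B$ crosses both $A^-$ and $A^+$, Lemma 3 shows that $A^-$ crosses $A^+$. Also $A^-$ crosses $Z$, so Lemma 3 shows that $Z$ crosses $A^+$. This is false, because $H_1<H_2<H^0<H^+$. Hence $\kappa=O(D)=O(\eta m/\kappa)$, proving Step 2.

**Step 3. The total weight is $O(\sqrt{\eta m})$.**

Let $\kappa$ now be the total weight, and suppose it exceeds a large constant times $\sqrt{\eta m}$. Cut each vote into at most 100 intervals, each carrying at most $\kappa/100+1$ of the $x$-marginal. This partitions $X$ into at most $10^6$ boxes.

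By Step 2, weight at least $3\kappa/4$ lies on pairs inside a single box. So weight at least $\kappa/2$ lies inside *rich* boxes, those containing weight at least $\kappa/(4\cdot10^6)$. Since $21(\kappa/100+1)<\kappa/2$, we can greedily choose eight rich boxes, no two of which use the same interval of any vote.

Margins between these boxes are constant, and their signs form a tournament. Every eight-vertex tournament contains a transitive one on four vertices. Number four such boxes $Y_1,\dots,Y_4$ in transitive order. Then $\mu_{12}\mu_{14}\mu_{32}\mu_{34}<0$, contradicting Lemma 4(b). ∎

### 2.4 Balanced cuts

Draw a graph with its vertices on a circle and its edges as chords. Call it *tame* if no three pairwise vertex-disjoint edges have exactly two crossing pairs. Arcs are read clockwise.

**Lemma 6.** *Give the vertices of a tame graph nonnegative weights of total $1$, each at most $1/1000$. There is a union $E$ of at most two arcs, with weight in $[0.01,0.99]$, such that at most six vertices meet all edges leaving $E$.*

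*Proof.* **Case 1: both open arcs of some edge $ab$ have weight at least $0.1$.**

Any two edges crossing $ab$ either share an endpoint or cross each other. So they can be listed as $a_ib_i$ for $1\le i\le t$, where the $a_i$ advance weakly along $(a,b)$ and the $b_i$ advance weakly along $(b,a)$. Put $(a_0,b_0)=(a,b)$ and $(a_{t+1},b_{t+1})=(b,a)$. The sets
$$E_i=[a,a_i)\cup[b,b_i)$$
increase from the empty set to the whole circle.

Every edge leaving $E_i$ meets $\{a,b,a_i,b_i\}$. Otherwise it would cross exactly one of the crossing edges $ab$ and $a_ib_i$. So we are done if some $E_i$ has weight in $[0.01,0.99]$.

If none does, the weight jumps from below $0.01$ at some $E_i$ to above $0.99$ at $E_{i+1}$. Take $E=[a_i,a_{i+1})$, whose weight lies in $[0.08,0.9]$. An edge leaving $E$ and avoiding $a,b,a_i,b_i,a_{i+1},b_{i+1}$ must stay in $E_{i+1}\setminus E_i$. It therefore joins $(a_i,a_{i+1})$ to $(b_i,b_{i+1})$. Such an edge would cross $ab$ without being on our list.

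**Case 2: every edge has an open arc of weight below $0.1$.**

Call this arc its *span*, and say that the edge *covers* the vertices in it. We claim that within clockwise weight $0.21$ of any vertex $u$ there is a vertex $t$ such that one vertex meets all edges covering $t$.

If $u$ is uncovered, take $t=u$. Otherwise choose an edge $e_1$ covering $u$ with inclusion-maximal span, ending at $t_1$. If $t_1$ is uncovered, take $t=t_1$. Otherwise choose an edge $e_2$ covering $t_1$ whose end $t$ is farthest clockwise. By maximality of $e_1$, the edges $e_1$ and $e_2$ cross.

An edge covering $t$ cannot start before $t_1$, by the choice of $e_2$. It cannot start after $t_1$, by tameness. So it starts at $t_1$, proving the claim.

Apply the claim to two vertices that split the circle into arcs of weight at least $0.49$, obtaining $t$ and $t'$. The arc $E=[t,t')$ has weight in $[0.28,0.72]$. Every edge leaving it meets or covers $t$ or $t'$, so four vertices suffice. ∎

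Tameness passes to subgraphs. Applying Lemma 6 recursively with uniform weights shows that a tame graph with $h$ vertices has $O(h\log 2h)$ edges.

**Lemma 7.** *For every $U\subseteq[m]$ with $|U|\ge1000k$, there is a union $E$ of two intervals such that $0.01\le|U\cap E|/|U|\le0.99$ and $\sum_xu_x(E)=\tilde O(k)$.*

*Proof.* We use a coarsening argument in the spirit of [11]. Cut $[m]$ into level-0 *windows* of length $k$, the last possibly shorter. Obtain each further level by merging consecutive pairs of windows, until one remains. Let $G_\ell$ join two level-$\ell$ windows $I<I'$ if the bundle $(X;I,I')$ is heavy. By Lemma 4(a), each $G_\ell$ is tame. Together these graphs have $\tilde O(m/k)$ vertices and edges.

Take a non-edge of $G_0$, and follow the ancestors of its two windows until they first coincide or form an edge. One level earlier they form a non-edge, of mass below $C_0\eta$, which includes the mass of the original pair. Each vertex or edge has at most four such pairs directly below it. So all non-edges of $G_0$ have total mass $\tilde O(\eta m/k)=\tilde O(k)$.

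Apply Lemma 6 to $G_0$, giving window $I$ the weight $|I\cap U|/|U|$. After complementing if necessary, $E$ is a union of two intervals of $[m]$. The sum $\sum_xu_x(E)$ is the total mass of the window pairs cut by $E$. Non-edges contribute $\tilde O(k)$. The cut edges all meet a set of at most six windows, so they contribute $O(k)$ by (3). ∎

### 2.5 The recursion

A *statistic* is a function $f:X\times[m]\to\{-3m,\dots,3m\}$. Its value on a partial assignment $\pi$ of candidates to positions is $\sum_xf(x,\pi(x))$, summed over the assigned candidates. Write $\sigma_U$ for the part of $\sigma$ that occupies $U$.

**Lemma 8.** *Let $|U|\ge1000k$. From $q$, $U$, the set $\sigma^{-1}(U)$ and $\tilde O(k)$ bits of advice, we can compute in polynomial time:*

- *a partition $U=U_1\cup U_2$ with $|U_j|\le0.99|U|$;*
- *the sets $X_j=\sigma^{-1}(U_j)$;*
- *$O(m/\eta)$ statistics with the following property. If $\pi$ maps each $X_j$ bijectively to $U_j$ and agrees with $\sigma_U$ on these statistics, then the pairs in $X_1\times X_2$ have the same total cost in $\pi$ as in $\sigma$.*

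*Proof.* Take $E$ from Lemma 7. Partition $[m]$ into intervals $I_0<\dots<I_4$ with $E=I_1\cup I_3$. Put $U_1=U\cap E$ and $U_2=U\setminus E$. We have
$$u_x(I_3)\le u_x(E)+q_x(I_1)q_x(I_3),$$
$$u_x(I_2)\le u_x(E)+q_x(I_0)q_x(I_2)+q_x(I_2)q_x(I_4).$$

Apply Lemma 5 to $I_0,\dots,I_3$ and to $I_1,\dots,I_4$. By (1), for each vote, the test of the third kind for $I_2,I_3$ has $q$-value $\tilde O(k)$. So does $\operatorname{Err}(X,E)$. By (2), these four tests contain only $\tilde O(k)$ pairs $(x,\sigma(x))$.

The advice lists the intervals and, for each of these tests, the mispredicted candidates. Correcting the predictions gives $X_1$ and $X_2$. It also gives, for every slab $S$ of every vote, the set
$$K_S=S\cap\sigma^{-1}(U\cap I_S),\qquad I_S\in\{I_2,I_3\}.$$

Up to a constant independent of $\pi$, the cost between $X_1$ and $X_2$ is
$$\sum_{x\in X_1,\,y\in X_2}\mu(x,y)\Big([\pi(y)\in I_0]+[\pi(x)\in I_3]\,[\pi(y)\in I_2]\Big).$$
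The part involving $I_0$ is a single statistic. Treat the other part one vote $v$ at a time.

For every $v$-slab, include the two statistics counting its members in $I_2$ and in $I_3$. These determine the contribution of pairs from different slabs, since $\mu_v$ is constant between two slabs.

For pairs within a slab $S$, suppose $I_S=I_3$; the other case is symmetric. Include the statistic counting members of $K_S$ in $I_3$. Together with the earlier count, it forces $S\cap\pi^{-1}(I_3)=K_S$. The contribution of $S$ is then
$$\sum_{y\in S\cap X_2}[\pi(y)\in I_2]\sum_{x\in K_S}\mu_v(x,y),$$
which is one more statistic. ∎

**Proof of Theorem A.** Try all advice strings for Lemmas 1 and 2. For each, run the following procedure on $([m],X,\varnothing)$, and output the best ranking found.

The procedure receives a set $U$ of positions, a set $X'$ of $|U|$ candidates, and a list of statistics with prescribed values. It returns a bijection $X'\to U$ with those values, or fails.

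1. If $|U|<1000k$, find a cheapest feasible bijection by brute force.
2. Otherwise try every advice string for Lemma 8, using $X'$ in place of $\sigma^{-1}(U)$. Discard strings that do not give a balanced partition with $|X_j|=|U_j|$.
3. Append the new statistics to the list. Try all values of all listed statistics on $U_1$ and on $U_2$ that are consistent with the prescribed totals.
4. Recurse on both parts, and return the cheapest union obtained.

Suppose the global advice is correct. We claim that whenever $\sigma_U$ is feasible for a call, the call returns an assignment whose internal cost is at most that of $\sigma_U$. This is clear in step 1. Otherwise, one branch uses the correct advice and the values attained by $\sigma$. By induction, its two results are internally no more expensive than $\sigma_{U_1}$ and $\sigma_{U_2}$. By Lemma 8, the cost between them equals that in $\sigma$. This proves the claim, so the output is optimal.

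The recursion has depth $O(\log m)$, so every list has $\tilde O(k)$ statistics. Each takes $O(m^2)$ possible values. Every call therefore has $2^{\tilde O(k)}$ branches, and the total time is $2^{\tilde O(k)}$. Depth-first enumeration uses polynomial space. ∎

## 3. The lower bounds

One construction, with two choices of parameters, proves Theorems B and C. Notation from Section 2 is not carried over.

### 3.1 The source problem

We reduce from the following form of SET SPLITTING. We are given sets of two or three Boolean variables, with each variable in at most three sets. We ask for an assignment that is nonconstant on every set. Let $N$ be the number of variable–set incidences.

Under ETH this problem has no $2^{o(N)}$ algorithm, by sparsification [8] and the following standard linear reduction from 3-SAT. Replace each clause $a\vee b\vee c$ by not-all-equal constraints on $(a,b,u)$ and $(\neg u,c,z)$, where $u$ is new and $z$ is shared by all clauses. Then replace each variable by a path of two-element sets, giving each occurrence its own path vertex of the appropriate parity.

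Place the incidences in distinct cells of a grid with $r$ rows and $c$ columns, so that the incidences of each set share a row.

- **Five voters.** Use one row per set and $c=3$. Put $\Delta=3$.
- **Three voters.** We also require the incidences of each variable to share a column. Put $h=\lceil\sqrt N\rceil$, $c=h+7$, $r=9h+1$ and $\Delta=r+c$. Greedily assign at most $h$ variables to each column, keeping variables that share a set in different columns. At most $h+6$ columns are unavailable at any step. Then assign the sets to rows greedily. Each column receives at most $3h$ incidences, so at most $9h$ rows are unavailable.

For signs $\zeta_z\in\{\pm1\}$ on the cells, let
$$H(\zeta)=\sum_{\{z,w\}\text{ of the same set}}\zeta_z\zeta_w-\sum_{\{z,w\}\text{ of the same variable}}\zeta_z\zeta_w.$$
The contribution of a set is smallest exactly when its signs are not all equal. The contribution of a variable is smallest exactly when its signs are all equal. So the instance is positive exactly when $\min H$ equals the sum of these individual minima.

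**Proposition 9.** *In either case, we can construct in polynomial time a profile with $O(\Delta rc)$ candidates and all margins $\pm1$, and an integer $C$, such that the optimal Kemeny cost is $C+2\min H$.*

This gives $O(N^{3/2})$ candidates for three voters and $O(N)$ for five. Adding two opposite votes changes no margin. When all margins are $\pm1$, the Kemeny cost is a constant plus the number of backward majority arcs, which is at most $m^2$. So Proposition 9 implies Theorems B and C. From now on, *cost* means the number of backward arcs.

### 3.2 The construction

We use weighted *items*. An item of weight $w$ stands for $w$ candidates that are consecutive in every vote. They appear in one order in odd-numbered votes and in the reverse order in even-numbered votes.

Some optimal ranking keeps each item consecutive and in its majority order ([4, Theorem 1]; see also [12]). We may therefore rank items, charging the product of their weights for each backward arc. Let $W$ be a sufficiently large constant integer multiple of $\Delta$.

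**Tokens.** Each cell $z=(i,j)$, used or not, has two *tokens* $x_z,x'_z$ of weight 2. The *base order* $<$ sorts cells lexicographically, with $x_z<x_z'$. The first three votes order the tokens as follows.

- Vote 1 sorts by increasing column, then by increasing row, with $x_z$ just before $x'_z$.
- Vote 3 sorts by decreasing row. Partition each row into groups $G_1,\dots,G_t$: one for each set, and a singleton for each unused cell. List the primed tokens of $G_t,\dots,G_1$, then the unprimed tokens of $G_1,\dots,G_t$. Within each group use decreasing base order.
- For three voters, vote 2 sorts by decreasing column. Within a column it uses the same pattern as vote 3, but the groups come from variables and are listed internally in increasing base order.
- For five voters, vote 2 orders the tokens in the reverse of vote 1.

**Markers.** We use Peters's gadget [12]. The orders $AEFBCD$, $BDFACE$, $CDEABF$ induce a tournament $\Gamma$ with all margins $\pm1$. Every order of $\Gamma$ has at least three backward arcs, with equality only for $ABCDEF$ and $DAEBFC$.

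Insert an extra vertex that is beaten by exactly a set $S\subseteq\Gamma$. Its least possible number of backward arcs is:

| Order of $\Gamma$ | $S=\{A\}$ | $S=\{A,E,F,B\}$ |
|---|---|---|
| $ABCDEF$ | 0 | 2 |
| $DAEBFC$ | 1 | 1 |

Each cell has a *left block* and a *right block*. A block consists of 16 distinct *markers* of weight $W$, in the order
$$Q\,Q\,Q\,Q\ \ P\ \ \Gamma\ \ P'\ \ Q'Q'Q'Q'.$$
The eight markers in $P,\Gamma,P'$ have type 1, and the other eight have type 2. Write $L=L_1\cup L_2$ and $R=R_1\cup R_2$ for the left and right markers, split by type.

**Cores.** Core $v$ is the token order of vote $v$ with the following insertions.

- In core 1, replace $x_zx_z'$ by
$$(PA)^L(PA)^R\ x_z\ (EFB)^L(EFB)^R\ x_z'\ (CDP')^L(CDP')^R,$$
using the two blocks of $z$.
- In core 2, put all $Q$ markers of each column immediately before that column's tokens, and all its $Q'$ markers immediately after them.
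- Each core $v\in\{1,2,3\}$ also contains a set $T_v$ of *tuners* of weight 1, specified below.

**The votes.** Add two *walls* $\Omega_1,\Omega_2$ of weight $4M$, where $M$ is the total weight of all other items. The first three votes are
$$\begin{aligned}
1:&\quad R_2,\ \text{core 1},\ L_2,\ \Omega_1,\ T_2,\ T_3,\ \Omega_2;\\
2:&\quad \Omega_1,\ T_1,\ T_3,\ \Omega_2,\ R_1,\ \text{core 2},\ L_1;\\
3:&\quad T_2,\ L,\ \Omega_2,\ \text{core 3},\ \Omega_1,\ R,\ T_1.
\end{aligned}$$
The remaining internal orders are as follows.

- In vote 3, $L$ and $R$ list their blocks in base order, with each $\Gamma$ ordered $CDEABF$.
- In vote 1, $L_2$ and $R_2$ reverse their orders in core 2.
- In vote 2, $L_1$ and $R_1$ reverse their orders in core 1, except that each $\Gamma$ is ordered $BDFACE$.
- Each $T_v$ has opposite orders in the two votes other than $v$.

For five voters, make one list for each variable, containing its unprimed tokens in base order. Make every other item a singleton list. Votes 4 and 5 concatenate these lists in opposite orders, keeping the order inside each list. They cancel on all pairs except those within a list.

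**The majority relation.** The following facts can be read from the votes.

1. A token and an item of $L_v$, $R_v$ or $T_v$ are compared as in core $v$. The other votes cancel.
2. Within $L$, and within $R$, the majority follows vote 3, except that each gadget induces $\Gamma$.
3. We have $\Omega_1\to\Omega_2$ and $L\to\{\Omega_1,\Omega_2\}\to R$. Every tuner $y$ has $\Omega_1\to y\to\Omega_2$. Every token $x$ has $\Omega_2\to x\to\Omega_1$.
4. The tuners induce a transitive tournament, in the order $T_1,T_2,T_3$.
5. Tokens $x<y$ have $\mu(x,y)=-1$, apart from $O(\Delta)$ exceptional pairs per token. Exceptional pairs share a row or column for three voters, and a row or variable for five.

No pair is unanimous in votes 1–3. For the pairs in facts 1–4 this is immediate from the votes. For a left and a right marker, vote 3 puts the left one first, and vote 1 or 2 disagrees. The same two-vote check handles markers against tuners: use votes 2 and 3 for $T_1$, votes 1 and 3 for $T_2$, and votes 1 and 2 for $T_3$. Two tokens are split by votes 1 and 2 if their columns differ, and by votes 1 and 3 otherwise.

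The incidences of a variable lie in different rows, so votes 4 and 5 only change some margins $\mu(x,y)$ with $x<y$ from $-1$ to $+1$. Hence all margins are $\pm1$.

**Choosing the tuners.** Let $S_x$ be the set of vertices that beat token $x$ in either of its own gadgets. It is $\{A\}$ for unprimed tokens and $\{A,E,F,B\}$ for primed ones. For $x$ in cell $(i,j)$, put
$$b_x=\sum_{y\text{ token}}\mu(x,y),\qquad h_x=6-2|S_x|+8(r+1-2i),\qquad\tau_x=\sum_{y\text{ tuner}}\mu(x,y).$$
We place $O(Wrc)$ tuners so that
$$b_x+Wh_x+\tau_x=0\quad\text{for every token }x.\tag{4}$$

By fact 5, $b_x=4ci-2c(r+1)+O(\Delta)$. Also $b_x$ is odd and $h_x$ is even. Therefore
$$(b_x+Wh_x)/2=ai+f(x)+\text{constant},$$
where $a=2c-8W$ and $f$ is integer-valued with $|f|=O(W)$. Let $\lambda=|a|+2\max|f|$. Let $\chi$ be 1 for primed tokens and 0 otherwise, and define
$$g_1=\lambda(2rj+2i+\chi)+f,\qquad g_2=-2\lambda rj,\qquad g_3=-\lambda(2i+\chi)+ai.$$
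Each $g_v$ is nondecreasing along the tokens of vote $v$, and $g_1+g_2+g_3=ai+f$.

Between consecutive tokens $x,y$ of core $v$, insert $g_v(y)-g_v(x)$ tuners. By fact 1, the left side of (4) is now an integer independent of $x$, of size $O(Wrc)$. Each extra tuner at the start or end of core 1 changes it by $-1$ or $+1$, so we can make it zero.

The total weight of all items is $O(Wrc)=O(\Delta rc)$, as required.

### 3.3 A normal form

Consider an optimal ranking of the items. Putting $\Omega_2$ before $\Omega_1$ costs $16M^2$, whereas the order "tokens, $L$, $\Omega_1$, tuners, $\Omega_2$, $R$" costs at most $5M^2$. So $\Omega_1$ comes first.

For an item of weight $w$, one extra backward arc with a wall costs $4Mw$. All its arcs with non-walls together cost at most $Mw$. By fact 3, $L$ lies left of both walls, $R$ lies right of both, and the tuners lie between them. Each token is on the left or the right. By fact 4, the tuners have no backward arcs among themselves.

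**Lemma 10.** *Some optimal ranking also has these properties. On each side, the markers follow vote 3, apart from the internal orders of the gadgets. Every token lies in one of the seven gaps inside or adjacent to its own gadget on its side.*

*Proof.* Consider one side. Let $\pi$ be its marker order. Let $\pi_0$ follow vote 3, except that each gadget is ordered internally as in $\pi$. Let $V$ be the number of pairs on which $\pi$ and $\pi_0$ disagree. By fact 2, each is a backward arc in $\pi$.

Gap $s$ is the gap after the first $s$ markers. Let $i(s)$ be the row of the next marker in $\pi_0$, or $r$ for the last gap. For a token $x$ in row $i_x$, count its backward arcs with these markers when it is inserted at gap $s$ of $\pi_0$. Let $e_x(s)$ be the excess of this count over its minimum on the seven gaps of its own gadget.

Move $x$ away from its gadget in either direction. By fact 1:

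- Leaving its own block adds 5 to the count, one at a time.
- Passing another block adds 8 if the block is in the column of $x$, and adds 0 otherwise.
- Inside another block, the count never falls more than 4 below its value on entry.

So outside the seven gaps, $e_x(s)\ge1+8\max\{0,|i(s)-i_x|-1\}$. In particular, for all $s$,
$$e_x(s)\ge|i(s)-i_x|.\tag{5}$$

Let $d(s)$ count the markers among the first $s$ of $\pi$ that are not among the first $s$ of $\pi_0$. This function is 1-Lipschitz and vanishes at both ends. As in [5],
$$\sum_sd(s)=\sum_y\max\{0,\pi_0(y)-\pi(y)\}\le V,$$
because a marker that has advanced $t$ places has overtaken at least $t$ others.

For a token $x$ on this side, let $s_x$ be its gap in $\pi$. Put $e_x=e_x(s_x)$ and $d_x=d(s_x)$. Replace $\pi$ by $\pi_0$, keeping the tokens in their gaps. This adds at most $2d_x$ backward arcs at $x$. Then move each token with $e_x>0$ to a best gap of its gadget.

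By (5), two tokens can change their relative order only if $|i_x-i_y|\le e_x+e_y$ and $\max\{e_x,e_y\}\ge1$. Each row has $2c$ tokens, so there are at most $10c\sum_xe_x$ such pairs, each of weight 4. For $W\ge40c$, the total saving is therefore at least
$$W^2V+2W\sum_x(e_x-2d_x)-40c\sum_xe_x\ \ge\ W^2V+W\sum_x(e_x-4d_x).\tag{6}$$

Call $x$ *bad* if $e_x<4d_x$. Let each bad token charge one unit to every gap $s$ with $|s-s_x|\le d_x/2$. There are at least $d_x$ such gaps. Each has $d(s)\ge d_x/2$, and by (5),
$$|i(s)-i_x|\le d_x/2+e_x<9d(s).$$
So gap $s$ is charged at most $36c\,d(s)$ times, and $\sum_{x\text{ bad}}d_x\le36cV$. Thus (6) is at least $W^2V-144cWV$, which is nonnegative for $W\ge144c$. ∎

### 3.4 The cost of a normal ranking

Let $\xi_x=-1$ if token $x$ is on the left, and $\xi_x=1$ if it is on the right. Call a cell *split* if its tokens are on opposite sides, and let $u$ be the number of unsplit cells. Apart from a constant, the cost has three parts.

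**Gadgets and their own tokens.** The table shows that the least cost of a gadget together with its tokens is $3W^2+2W\kappa$. Here $\kappa=0,0,1,2$ when it holds no token, only $x_z$, only $x'_z$, or both, respectively. A non-optimal order of $\Gamma$ does not help, since $W^2\ge4W$. So a split cell has least cost $6W^2+2W$, and an unsplit cell costs at least $2W$ more.

**Tokens against other non-tokens.** This cost depends only on the token's side. Move $x$ from the end of its left gadget to the start of its right gadget. Its number of backward arcs with markers changes by
$$5+8(r-i)-8(i-1)-5.$$
The arcs with the adjacent gadget, already counted in the first part, number $6-|S_x|$ before the move and $|S_x|$ after it. Removing them leaves a change of exactly $h_x$. The two walls cancel, and the tuners contribute $\tau_x$. Since tokens have weight 2, this part is a constant plus $\sum_x(Wh_x+\tau_x)\xi_x$.

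**Pairs of tokens.** For $x<y$, token $x$ comes after $y$ exactly when $\xi_x=1$ and $\xi_y=-1$, unless the two belong to one unsplit cell. Up to a constant and an error of at most $4u$, these pairs cost
$$\sum_{x<y}\mu(x,y)(1+\xi_x)(1-\xi_y)=\text{constant}+\sum_xb_x\xi_x+\Psi(\xi),$$
where $\Psi(\xi)=-\sum_{x<y}\mu(x,y)\xi_x\xi_y$.

The linear terms cancel by (4). So, for a polynomial-time computable constant $C'$, the cost is at least
$$C'+\Psi(\xi)+(2W-4)u,\tag{7}$$
and equality is attainable for every $\xi$ with $u=0$.

**All cells are split.** By fact 5,
$$\Psi(\xi)=\tfrac12\Big(\sum_x\xi_x\Big)^2-rc+\Psi'(\xi),$$
where the quadratic form $\Psi'$ has bounded coefficients and $O(\Delta)$ terms per token. Flip one token in each unsplit cell. This makes the square zero and changes $\Psi'$ by $O(\Delta u)$. By the choice of $W$, expression (7) is therefore minimized with $u=0$.

**Evaluating $\Psi$.** Now write $\xi_{x_z}=\zeta_z$ and $\xi_{x'_z}=-\zeta_z$. For cells $z<w$, vote $v$ contributes
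$$-\mu_v(x_z,x_w)-\mu_v(x_z',x_w')+\mu_v(x_z,x_w')+\mu_v(x_z',x_w)$$
to the coefficient of $\zeta_z\zeta_w$ in $\Psi$. This is zero if the vote puts both tokens of one cell before both tokens of the other. That covers vote 1, different rows in vote 3, and different columns in vote 2.

Within a row of vote 3, the last two terms cancel. The first two cancel for different groups and sum to $+2$ for the same set.

For three voters, the same calculation in vote 2 gives $-2$ for the same variable and zero otherwise. For five voters, vote 2 contributes nothing, and votes 4 and 5 together give this same $-2$.

Hence $\Psi=2H(\zeta)+\text{constant}$ on split configurations. This proves Proposition 9, and with it Theorems B and C. ∎
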